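\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{ex}{Example}

\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\CC{\mathbb{C}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathcal{O}}
\newcommand\dd{\mathbf{d}}

\begin{document}
\title{Three equations and many nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Miyaoka's bound for the number of nodes of a surface is asymptotically sharp for complete intersections, in every codimension $\geq 3$. For three equations of degree $d$ in $\P^5$ the maximal number of nodes is $2d^5+O(d^4)$. For three quartics it is exactly $1152$, and our extremal surface is a quotient of the ball.
\end{abstract}

\maketitle

\section{Introduction}
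This note is about an old question: how many nodes can a surface have, given the degrees of its equations? We work over $\CC$, and call a surface \emph{nodal} if its singularities are ordinary double points. Let $\mu(d_1,\ldots,d_c)$ be the maximal number of nodes of a nodal complete intersection of type $(d_1,\ldots,d_c)$ in $\P^{c+2}$. We will prove (\S 3) that
\[ 2d^2(d-1)^3\ \leq\ \mu(d,d,d)\ \leq\ 2d^3(d-1)^2\qquad\mbox{for all }\ d\geq 2\ . \]
The upper bound is Miyaoka's \cite{M}; the lower bound is new, and the ratio of the two is $1-\frac1d$. Thus $\mu(d,d,d)\sim 2d^5$. It follows that \emph{Miyaoka's bound is asymptotically sharp for complete intersections in $\P^n$, for each $n\geq 5$}, and also in every smooth projective fivefold. For $d=4$ the bound is attained (\S 4):
\[ \mu(4,4,4)=1152\ . \]
Both results come from the same three equations, which we study in \S 2.

For surfaces in $\P^3$ the maximum is known in degree $\leq 6$ (\cite{B1}, \cite{Ba}, \cite{JR}). In large degree, Chmutov's surfaces have about $\frac{5}{12}d^3$ nodes \cite{C}, while Miyaoka's bound is about $\frac49d^3$. In higher codimension, the canonical image of the Schoen surface gives $\mu(2,4)=40$ (\cite{CMR}, \cite{RRS}), and Beauville \cite{B2} describes two families of type $(2,2,2,2)$ with $48$ nodes, one of which contains the surface of cuboids; the bound there is $49$. To our knowledge the asymptotic behaviour of $\mu$ had not been determined for any unbounded sequence of types. Our results do not settle the asymptotic question in $\P^3$ or $\P^4$.

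The surface of cuboids, which was our starting point, is the inverse image of a plane under the map which squares the coordinates. It is thus one of the coverings of $\P^2$ branched along lines studied by Hirzebruch \cite{H1}. We replace the squares by a rational function with few critical values. The idea of producing nodes by matching critical values is due to Chmutov, who used Chebyshev polynomials.

\medskip
\section{The surface attached to a rational function}

Let $f,g$ be two binary forms of degree $d\geq 2$ with no common zero in $\P^1$, and let $R=f/g:\P^1\rightarrow\P^1$. We will say that $R$ is \emph{admissible} if its critical points have ramification index $2$, and $0$ and $\infty$ are not critical values. Then $R$ has $2d-2$ critical points. We denote by $N(R)$ the number of ordered triples $(p,q,r)$ of critical points, not necessarily distinct, such that
\[ R(p)\,R(q)\,R(r)=1\ . \]

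We write a point of $\P^5$ as $(x;y;z)$, with $x,y,z\in\CC^2$. Let $\Sigma\subset\P^5$ be defined by
\begin{equation}\label{eq}
g(x)=f(y)\quad,\quad g(y)=f(z)\quad,\quad g(z)=f(x)\ .
\end{equation}
The six forms $f(x),g(x),f(y),g(y),f(z),g(z)$ have no common zero, so they define a finite morphism $\P^5\rightarrow\P^5$, and $\Sigma$ is the inverse image of a plane. Hence $\Sigma$ is a surface, complete intersection of type $(d,d,d)$. It comes with a finite morphism $\pi:\Sigma\rightarrow\P^2$, with coordinates
\[ a=f(x)=g(z)\quad,\quad b=f(y)=g(x)\quad,\quad c=f(z)=g(y)\ . \]

\begin{prop}\label{nodes}
If $R$ is admissible, the surface $\Sigma$ is nodal, with exactly $d^2N(R)$ nodes.
\end{prop}
\pr We start with an observation. Let $w\in\CC^2\smallsetminus\{0\}$, and suppose that $\lambda\,\mathrm{d}f(w)=\lambda'\,\mathrm{d}g(w)$ with $(\lambda,\lambda')\neq(0,0)$. By Euler's relation, $[w]\in\P^1$ is a multiple zero of $\lambda f-\lambda' g$, that is, a critical point of $R$ with value $\lambda'/\lambda$. Since $R$ is admissible, the numbers $\lambda,\lambda',f(w),g(w)$ \emph{are all nonzero}.

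Let $(x;y;z)$ be a singular point of $\Sigma$. The differentials of the equations (\ref{eq}) are linearly dependent at this point, so there exists $(\alpha,\beta,\gamma)\neq 0$ with
\[ \alpha\,\mathrm{d}f(x)=\beta\,\mathrm{d}g(x)\quad,\quad \beta\,\mathrm{d}f(y)=\gamma\,\mathrm{d}g(y)\quad,\quad \gamma\,\mathrm{d}f(z)=\alpha\,\mathrm{d}g(z)\ . \]
If two of the vectors $x,y,z$ were zero, the third one would be zero by (\ref{eq}). So by cyclic symmetry we can assume $y\neq0$ and $z\neq 0$. One of the pairs $(\beta,\gamma)$, $(\gamma,\alpha)$ is nonzero, and the observation gives $\gamma\neq0$. Then it applies to both $y$ and $z$, and shows that $a,b,c$ are nonzero. Thus the singular points lie in the open subset $\Sigma^{\mathrm o}$ of $\Sigma$ where $abc\neq 0$.

\smallskip
Put $U:=R^{-1}(\CC^*)$, and let $T\subset U^3$ be the surface $R(p)R(q)R(r)=1$. On $\Sigma^{\mathrm o}$ the vectors $x,y,z$ are nonzero, and $R$ takes on their classes the values $a/b$, $b/c$, $c/a$. So we have a morphism
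\[ \rho:\Sigma^{\mathrm o}\rightarrow T\quad,\quad \rho(x;y;z)=([x],[y],[z])\ . \]
Locally on $U^3$, choose holomorphic liftings $\tilde p,\tilde q,\tilde r$ of $p,q,r$ to $\CC^2\smallsetminus\{0\}$. The points of $\P^5$ above $(p,q,r)$ are written uniquely $(s\tilde p\,;t\tilde q\,;\tilde r)$ with $s,t\in\CC^*$. In this chart the system (\ref{eq}) is equivalent to
\begin{equation}\label{chart}
s^d=\frac{g(\tilde r)}{f(\tilde p)}\quad,\quad t^d=\frac{f(\tilde r)}{g(\tilde q)}\quad,\quad R(p)R(q)R(r)=1\ .
\end{equation}
Therefore $\rho$ is an \'etale covering of degree $d^2$.

Near one of its points $(p_0,q_0,r_0)$, the surface $T$ is given by
\[ \log\frac{R(p)}{R(p_0)}+\log\frac{R(q)}{R(q_0)}+\log\frac{R(r)}{R(r_0)}=0\ . \]
It is smooth there unless $p_0,q_0,r_0$ are all critical. In that case each of the three terms is the square of a local coordinate on the corresponding factor, so we have a node. Since $U$ contains all the critical points, $T$ has $N(R)$ nodes, and $\Sigma$ has $d^2N(R)$.\qed

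\begin{ex}
Take $f=x_0^2+x_1^2$ and $g=x_0^2-x_1^2$. The two critical values are $1$ and $-1$, so $N(R)=4$. We get an intersection of $3$ quadrics with $16$ nodes, that is, a Kummer surface.
\end{ex}

\medskip
\section{Surfaces of large degree}

Let us first recall the upper bound. Miyaoka's theorem (\cite{M}, Theorem 1.1 and \S 2) says that if $S$ is a smooth projective surface with $K_S$ nef, containing $\nu$ disjoint smooth rational curves of square $-2$, then
\begin{equation}\label{miy}
\nu\leq\frac29\,\bigl(3c_2(S)-K_S^2\bigr)\ .
\end{equation}
We apply it to the minimal resolution $S$ of a nodal complete intersection of type $\dd=(d_1,\ldots,d_c)$. Put
\[ \delta=\prod d_j\quad,\quad \sigma_1=\sum (d_j-1)\quad,\quad \sigma_2=\sum(d_j-1)^2\ . \]
The canonical bundle of $S$ is the pull back of $\O(\sigma_1-3)$; we assume $\sigma_1\geq3$, so that it is nef. Nodes do not affect $K^2$ and $\chi(\O)$, so by Noether's formula $S$ has the Chern numbers of a smooth complete intersection of type $\dd$:
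\begin{equation}\label{chern}
K_S^2=\delta\,(\sigma_1-3)^2\quad,\quad K_S^2-2c_2(S)=\delta\,\bigl(c+3-\textstyle\sum d_j^2\bigr)=\delta\,(3-2\sigma_1-\sigma_2)\ .
\end{equation}
Thus (\ref{miy}) reads
\[ \mu(\dd)\leq M(\dd):=\frac{\delta}{9}\,(\sigma_1^2+3\sigma_2)\ . \]
In particular $M(d)=\frac49d(d-1)^2$ and $M(d,d,d)=2d^3(d-1)^2$.

\smallskip
To make $N(R)$ large we want the critical values of $R$ to lie in a small subgroup of $\CC^*$. A fibre of $R$ contains at most $d/2$ of the $2d-2$ critical points, so for $d>4$ we need at least $4$ critical values. The fourth roots of unity turn out to be enough.

\begin{prop}\label{main}
For every $d\geq2$ we have $\ 2d^2(d-1)^3\leq\mu(d,d,d)\leq 2d^3(d-1)^2$.
\end{prop}
\pr We have just seen the upper bound. Consider in the symmetric group $\mathfrak{S}_d$ the elements
\[ \tau=(1\ 2)(3\ 4)\cdots\qquad\mbox{and}\qquad \tau'=(2\ 3)(4\ 5)\cdots\ . \]
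They are products of $m=\lfloor\frac d2\rfloor$ and $m'=\lfloor\frac{d-1}2\rfloor$ disjoint transpositions respectively, with $m+m'=d-1$. Two consecutive integers are exchanged by $\tau$ or by $\tau'$, so they generate a transitive subgroup.

The fundamental group of $\P^1\smallsetminus\{1,-1,i,-i\}$ is generated by loops $\ell_1,\ell_{-1},\ell_i,\ell_{-i}$ around the four points, with the single relation $\ell_1\ell_{-1}\ell_i\ell_{-i}=1$. Since $\tau^2=\tau'^2=1$, we get a transitive action on $\{1,\ldots,d\}$ by sending $\ell_{\pm1}$ to $\tau$ and $\ell_{\pm i}$ to $\tau'$. By the Riemann existence theorem this is the monodromy of a covering $R:C\rightarrow\P^1$ of degree $d$, where $C$ is a smooth connected projective curve. It has $m$ critical points above each of $1,-1$, and $m'$ above each of $i,-i$; they all have index $2$, and there are no others. The Hurwitz formula gives
\[ 2g(C)-2=-2d+2m+2m'=-2\ , \]
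so $C\cong\P^1$, and $R$ is an admissible rational function.

There are $16$ triples of fourth roots of unity with product $1$. Four of them have real entries; the other $12$ have one real entry and two imaginary ones. Hence
\[ N(R)=4m^3+12\,m\,m'^2=2(m+m')^3+2(m-m')^3\ \geq\ 2(d-1)^3\ , \]
and we conclude by Proposition \ref{nodes}.\qed

\begin{ex}
For $d=5$, put $\kappa=1+2i$ and
\[ f=x_0\,(x_0^4-\kappa x_1^4)\quad,\quad g=x_1\,(x_1^4-\kappa x_0^4)\ ; \]
this is the classical formula for the complex multiplication of the lemniscatic sine. We have
\[ f-g=(x_0-x_1)\bigl(x_0^2+(1+i)x_0x_1+x_1^2\bigr)^2\ , \]
and $R$ is multiplied by $i$ when $x_0$ is. So $R$ has $2$ critical points above each fourth root of unity, and (\ref{eq}) defines an intersection of three quintics with $3200$ nodes. Miyaoka's bound is $4000$.
\end{ex}

\smallskip
The result passes from $\P^5$ to other ambient spaces.

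\begin{prop}\label{amb}
$1)$ Let $Y$ be a smooth projective variety of dimension $5$, and $H$ an ample, base point free divisor on $Y$. Let $\mu^{}_Y(d)$ be the maximal number of nodes of a nodal surface which is the complete intersection of three divisors in $|dH|$. Then
\[ \mu^{}_Y(d)\geq 2d^2(d-1)^3\,H^5\quad\mbox{for } d\geq 2\ ,\qquad\mbox{and}\qquad \mu^{}_Y(d)=2d^5H^5+O(d^4)\ . \]

$2)$ Let $n\geq5$, and $\dd=(d,d,d,e_1,\ldots,e_{n-5})$. When $d$ tends to infinity and the ratios $e_j/d$ tend to $0$, the quotient $\mu(\dd)/M(\dd)$ tends to $1$.
\end{prop}
\pr $1)$ Six general sections of $\O_Y(H)$ define a finite morphism $\psi:Y\rightarrow\P^5$ of degree $H^5$. Let $\Sigma$ be the surface constructed in Proposition \ref{main}, and let $\Sigma'$ be its image by a general element of $\mathrm{PGL}_6(\CC)$. Then $\psi^{-1}(\Sigma')$ is a complete intersection of three divisors in $|dH|$. By Kleiman's transversality theorem \cite{K}, it is smooth above the smooth locus of $\Sigma'$. The nodes of $\Sigma'$ lie outside the branch locus of $\psi$, so each of them gives $H^5$ nodes. This proves the lower bound.

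Now let $S$ be the minimal resolution of any nodal complete intersection of three divisors in $|dH|$. Its canonical class is the pull back of $K_Y+3dH$, which is nef for $d$ large. As above $S$ has the Chern numbers of a smooth complete intersection, namely
\begin{align*}
K_S^2&=d^3H^3\cdot(K_Y+3dH)^2=9d^5H^5+O(d^4)\ ,\\
c_2(S)&=d^3H^3\cdot\bigl(c_2(Y)+3d\,H\cdot K_Y+6d^2H^2\bigr)=6d^5H^5+O(d^4)\ .
\end{align*}
So (\ref{miy}) gives $\mu^{}_Y(d)\leq 2d^5H^5+O(d^4)$.

\smallskip
$2)$ Taking for $Y$ a smooth complete intersection of type $(e_1,\ldots,e_{n-5})$ in $\P^n$, we obtain
\[ \mu(\dd)\geq 2d^2(d-1)^3\prod e_j\ . \]
Under our hypothesis $\sigma_1\sim 3d$ and $\sigma_2\sim3d^2$, hence $M(\dd)\sim 2d^5\prod e_j$.\qed

\medskip
\section{Three quartics with 1152 nodes}

In degree $4$ three critical values suffice. Consider the forms
\[ f=x_0^4+2\sqrt{-3}\,x_0^2x_1^2+x_1^4\quad,\quad g=x_0^4-2\sqrt{-3}\,x_0^2x_1^2+x_1^4\quad,\quad h=x_0x_1(x_0^4-x_1^4)\ , \]
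whose zeros are the vertices of two opposite tetrahedra and of an octahedron. They satisfy the classical identity
\begin{equation}\label{tet}
f^3-g^3=12\sqrt{-3}\ h^2\ ,
\end{equation}
which is checked by expanding. Let $\Sigma$ be the surface (\ref{eq}) defined by these forms $f$ and $g$. Like the surfaces of \cite{B2}, it has a double covering branched exactly at its nodes.

\begin{prop}\label{quart}
$1)$ The surface $\Sigma$ is nodal, with $1152$ nodes. Hence $\mu(4,4,4)=1152$.

$2)$ There is a smooth surface $X$ and a double covering $X\rightarrow\Sigma$ branched exactly at the nodes. The surface $X$ has $K_X^2=4608$ and $c_2(X)=1536$; its universal covering is the unit ball in $\CC^2$.
\end{prop}
\pr $1)$ The forms $f$ and $g$ have no common zero, and $h$ has $6$ simple zeros. By (\ref{tet}), the fibre of $R=f/g$ above each cube root of unity consists of two points of index $2$. This accounts for the $6$ critical points of $R$; so $R$ is admissible, and its critical points are the zeros of $h$. Given two critical points $p,q$, there are two critical points $r$ with $R(p)R(q)R(r)=1$. Thus $N(R)=72$, and by Proposition \ref{nodes} the surface $\Sigma$ has $16\times72=1152$ nodes. On the other hand $M(4,4,4)=2\cdot4^3\cdot3^2=1152$.

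\smallskip
$2)$ By (\ref{tet}), the sections $h(x)^2$, $h(y)^2$, $h(z)^2$ of $\O_\Sigma(12)$ are equal, up to a common constant factor, to $a^3-b^3$, $b^3-c^3$, $c^3-a^3$. Therefore
\[ h(x)^2+h(y)^2+h(z)^2=0\qquad\mbox{on }\ \Sigma\ . \]
At a common zero of $h(x),h(y),h(z)$ we have $a^3=b^3=c^3$, hence $abc\neq0$; then $x,y,z$ are nonzero and their classes are critical points of $R$. So these common zeros are exactly the nodes of $\Sigma$.

We define $X$ in the total space of $\O_\Sigma(3)\oplus\O_\Sigma(3)$, with fibre coordinates $(u,v)$, by
\[ u^2=h(x)+ih(y)\quad,\quad v^2=h(x)-ih(y)\quad,\quad uv=ih(z)\ . \]
Let $Q\subset\CC^3$ be the cone $\xi\eta=\zeta^2$. Once we trivialize $\O_\Sigma(1)$ locally, the three right hand sides define a map $\theta$ from an open subset of $\Sigma$ to $Q$, and $X$ is the pull back by $\theta$ of the double covering
\[ \CC^2\rightarrow Q\quad,\quad (u,v)\mapsto(u^2,v^2,uv)\ . \]
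Outside the nodes $\theta$ avoids the vertex of $Q$, so $X\rightarrow\Sigma$ is \'etale of degree $2$ there. Near a node we use the chart (\ref{chart}), in which
\[ h(x)=s^6h(\tilde p)\quad,\quad h(y)=t^6h(\tilde q)\quad,\quad h(z)=h(\tilde r)\ . \]
Since $h$ has simple zeros and $\rho$ is \'etale, these three functions generate the maximal ideal of the node. So $\theta$ embeds the germ of $\Sigma$ into the germ of $Q$ at its vertex. As the latter is reduced and irreducible of dimension $2$, $\theta$ is a local isomorphism. Thus $X$ is smooth, with one point above each node; in particular it is connected.

The covering is \'etale outside a finite set, so $K_X$ is the pull back of $K_\Sigma=\O_\Sigma(6)$. It is therefore ample, and $K_X^2=2\cdot64\cdot36=4608$. By (\ref{chern}) the minimal resolution of $\Sigma$ has $c_2=2496$, so the topological Euler number of $\Sigma$ is $2496-1152=1344$, and
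\[ c_2(X)=2\cdot1344-1152=1536\ . \]
Hence $K_X^2=3c_2(X)$. By Yau's theorem \cite{Y}, a surface with ample canonical bundle which satisfies this equality is covered by the ball.\qed

\begin{rem}
Here is what led us to the equations (\ref{eq}); it plays no role in the proofs. When the critical values of $R$ are $k$-th roots of unity, the branch locus of $\pi:\Sigma\rightarrow\P^2$ is contained in the Ceva arrangement
\[ (a^k-b^k)(b^k-c^k)(c^k-a^k)=0\ , \]
and the nodes lie above the $k^2$ triple points where $a^k=b^k=c^k$. These arrangements are a well-known source of ball quotients (\cite{H1}, \cite{BHH}). With ramification index $2$ along the lines, the cases $k=3$ and $k=4$ give equality in the orbifold Miyaoka--Yau inequality; for $k=4$ the three quadruple points are cusps. For $k=3$, Hirzebruch's covering of exponent $2$ is an intersection of $6$ quadrics in $\P^8$ with $384$ nodes, and it also attains Miyaoka's bound. Coverings of a non compact ball quotient were used to approach the line $K^2=3c_2$ by Hirzebruch \cite{H2} and by Roulleau and Urz\'ua \cite{RU}. The point of Proposition \ref{main} is that, for the orbifold Chern numbers, this can be done with nodal complete intersections in a fixed projective space.
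\end{rem}

\end{document}
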